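# Cantor Julia sets of positive area

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every sufficiently large degree we construct a real polynomial, with all critical points real and simple, whose Julia set is a Cantor set of positive area. We also construct a non-renormalizable real polynomial with only repelling cycles whose Julia set is connected, locally connected and of positive area. The construction uses three recurrent critical orbits. It does not use Siegel disks or parabolic implosion.

## 1. Introduction

### Known results

Buff and Chéritat [BC] found the first polynomial Julia sets of positive area. Avila and Lyubich [AL] found locally connected examples among Feigenbaum polynomials. Qiao and Qu [QQ] found a non-renormalizable cubic example with a Cremer point. To our knowledge, every known polynomial example has an irrationally indifferent cycle or is infinitely renormalizable.

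Without these two features, the known results give zero area:

- Cubic polynomials with Cantor Julia sets have Julia sets of zero area (McMullen, see [BH, Theorem 5.9]).
- So do at most finitely renormalizable quadratic polynomials without irrationally indifferent cycles (Lyubich [L], Shishikura [S]).
- A recent computer-assisted preprint [Z] obtains zero area for the quartic Fibonacci polynomial.

Nowicki and van Strien [NS] announced positive area for Fibonacci polynomials of high degree in 1994, but Buff found a gap in their argument.

Yang [Y] constructed Cantor Julia sets of Hausdorff dimension two. He asked whether they can have positive area, and suggested that they might not. He, Xiao and Yang [HXY] used his examples to obtain *Cantor bubble* Julia sets of dimension two. These are Julia sets consisting of countably many disjoint Jordan curves and uncountably many points, with exactly one multiply connected Fatou component. Cantor Julia sets of positive area are known for non-autonomous iteration [P], where the map changes at every step.

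### New results

**Theorem A.** For every sufficiently large $d$ there is a real polynomial of degree $d$, with all finite critical points real and simple, whose Julia set is a Cantor set of positive area.

Call a polynomial $P$ with connected Julia set *non-renormalizable* if the only connected filled Julia set of a polynomial-like restriction of an iterate of $P$ is $K(P)$ itself.

**Theorem B.** There is a non-renormalizable real polynomial, with real critical values and all periodic points in $\mathbb C$ repelling, whose Julia set is connected, locally connected and of positive area.

**Theorem C.** For every sufficiently large $d$ there is a real polynomial of degree $d$ with a Cantor bubble Julia set of positive area.

Theorem A answers Yang's question. Theorems A and B show that the zero-area theorems of McMullen and of Lyubich and Shishikura fail in high degree. Our degrees are very large, and we make no claim about unicritical polynomials.

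### The idea

We use three critical points of large order $N$. In Theorem A each is replaced by a chain of simple critical points. We construct shrinking coordinate charts, with chart $n$ centered at critical point $n \bmod 3$. In each chart, some iterate is close to $u\mapsto 2-u^N$ and has a repelling fixed point near $1$.

A small disk around this fixed point lies about half inside and half outside the unit circle. Both halves follow the critical orbit for a while and then separate from it. We arrange that most of the outer half separates near the fixed point of chart $n-1$, and most of the inner half near the fixed point of chart $n+2$. This resembles a random walk with equally likely steps $-1$ and $+2$, so a set of positive area never escapes.

The random walk viewpoint comes from [BKNS], [NS] and [AL]. Renormalizing maps with several branches goes back to [LM].

### Tools and conventions

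Besides classical complex dynamics and the Schauder–Tychonoff fixed point theorem, we use two results. Neither enters the area estimate.

- **(T1)** [QY], [KS]. A component of the filled Julia set of a polynomial is a point, unless some forward image of it is a periodic component containing a critical point.
- **(T2)** [KS]. The connected Julia set of a non-renormalizable polynomial with all periodic points in $\mathbb C$ repelling is locally connected.

Throughout, $N=2^\nu$ is large, and
$$L=\log N,\qquad \varepsilon=N^{-1/2},\qquad I=[2-\varepsilon,2+\varepsilon],\qquad j_*=\lfloor N\log 2/L\rfloor .$$
Write $D(p,r)$ for an open disk and $D_r=D(0,r)$. Put
$$\Omega=D(-1,\,1.5),\qquad \Omega'=D(-1,\,2.9).$$
Then $D_{1/2}\cup D(-2,\frac12)\subset\Omega$ and $D_{1.9}\subset\Omega'\subset D_4$.

Constants in $O(\cdot)$ and $\asymp$ are independent of $N$, of the chart and of the parameters. The symbol $o(1)$ refers to $N\to\infty$, with the same uniformity. A holomorphic function is *real* if it commutes with conjugation. All $N$-th roots are principal.

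A function $g$ has *bounded distortion* if $\sup|g'|/\inf|g'|=O(1)$. If this holds on $D(p,r)$, the Schwarz lemma gives
$$g'(z)=g'(p)\bigl(1+O(|z-p|/r)\bigr).\tag{1}$$

## 2. A general statement

Let $X$ be a disjoint union of finitely many copies of $\mathbb C$. Let $f:U\to X$ be holomorphic, with $U\subset X$ open. Let $U_k$ be the domain of $f^k$, and put $K=\bigcap_k U_k$.

Write $z\to z'$ if $f^k(z)=z'$ for some $k\ge1$. In each family of such relations below, $k$ does not depend on the point.

**Definition.** Let $B$ be a compact cube, possibly a point. A *seed* consists of the following data, depending on a parameter $(b,a_0,a_1,a_2)\in B\times I^3$.

First, there are a point $\theta\in B$ and real holomorphic functions $\chi_i,Y_i$ on $D_4$, for $i=0,1,2$. They depend continuously on the parameter and satisfy
$$\chi_i(a_i)=0,\qquad |\chi_i'+1|\le\varepsilon,\qquad |Y_i-2|\le\varepsilon,\qquad |Y_i'|\asymp N^{-q},\tag{2}$$
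where $q\in\{2,3\}$ is fixed.

Second, for each parameter with $\theta=b$, there are a map $f$ as above and three affine charts $\phi_i(u)=c_i+\rho_i u$ into $X$. Put $\phi_{-1}=\phi_2$. We require, for $n=0,1,2$ and $z\in D_4$:

- **(D0)** For some $k$, the map $f^k\circ\phi_n$ is defined on $D_3$ and is a function of $u^N$.
- **(D1)** If $u^N=\chi_n(z)$, then $\phi_n(u)\to\phi_n(z)$.
- **(D2)** $\phi_n(\pm Y_n(z))\to\phi_{n-1}(z)$.

Explicit seeds are given in Sections 5 and 6.

**Theorem D.** If $N$ is large enough, depending only on the constants in (2), then every seed has a parameter with $\theta=b$ such that, for $i=0,1,2$:

1. the point $c_i$ lies in $K$, is recurrent, and has an infinite orbit;
2. there are $C,\alpha>0$ with $\operatorname{area}(D(c_i,r)\setminus K)\le Cr^{2+\alpha}$ for all small $r$.

In particular, $K$ has positive area.

## 3. Renormalization

We first define a formal recursion for an arbitrary parameter $(b,a_0,a_1,\dots)\in B\times I^{\mathbb N}$. We then choose the parameter so that the recursion describes the dynamics.

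**Lemma 1.** Let $\chi$ be real and holomorphic on $D_4$, with $|\chi'+1|\le\varepsilon$ and a zero in $I$. Then $\Gamma=\chi^{1/N}$ is defined on $\Omega'$, and $\Gamma=1+O(1/N)$ there. There is a real number $\lambda=-N(1+O(\varepsilon))$ such that
$$\lambda^k(\Gamma^k)'(z)=\frac{1+O(\varepsilon)}{2-z}\qquad(z\in\Omega',\ k\ge1),\tag{3}$$
uniformly in $k$. Here $\Gamma^k$ is the $k$-th iterate.

*Proof.* On $\Omega'$ we have $\chi(z)=2-z+O(\varepsilon)$ and $\operatorname{Re}(2-z)>0.1$. Hence $\Gamma=1+O(1/N)$ and
$$\Gamma'(z)=\frac{\Gamma(z)\chi'(z)}{N\chi(z)}=-\frac{1+O(\varepsilon)}{N(2-z)}.$$
So $\Gamma$ contracts $\Omega'$ by a factor $O(1/N)$ towards a real fixed point $\beta$. Put $\lambda=1/\Gamma'(\beta)$. This gives (3) for $k=1$.

By (1), each further factor in the chain rule satisfies $\lambda\Gamma'(\Gamma^i z)=1+O(|\Gamma^iz-\beta|)$. The product of these factors over $i\ge1$ is $1+O(1/N)$. ∎

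Write $\Gamma_n,\lambda_n$ for the objects associated with $\chi_n$. Put $s_2=1$. For $n\ge3$ define
$$A_n(z)=\chi_{n-3}\bigl(Y_{n-3}(s_{n-1}z)\bigr),\qquad \Pi_n(z)=-Y_{n-1}\bigl(-Y_{n-2}(z)\bigr),$$
$$\Phi_n=A_n\circ\Gamma_{n-1}^N\circ\Pi_n .$$
Since $N-1$ is odd, there is a unique real $s_n$ with
$$s_n^{N-1}=-\Phi_n'(0).$$
For $0\le j\le N$ put
$$p_{n,j}=\Gamma_{n-1}^{j}\bigl(\Pi_n(s_na_n)\bigr),\qquad
\Psi_{n,j}(z)=s_n^{-N}\Bigl(A_n\bigl(\Gamma_{n-1}^{N-j}(z)\bigr)-A_n(p_{n,N})\Bigr).$$
Thus $\Psi_{n,j}(p_{n,j})=0$. Finally put
$$\chi_n(z)=\Psi_{n,0}\bigl(\Pi_n(s_nz)\bigr),\qquad Y_n=(\Psi_{n,j_n})^{1/N},$$
where $j_n\in\{j_*,j_*+1\}$ is chosen so that $\Psi_{n,j_n}(0)>0$.

**Lemma 2.** For all $n\ge3$ these objects are well defined, real, and continuous in the parameter. They have the following properties.

**(a)** $|s_n|=(1+o(1))/N$.

**(b)** The function $\chi_n$ has bounded distortion on $D_{N/3}$. Moreover $\chi_n(a_n)=0$, and $|\chi_n'+1|\le\varepsilon$ on $D_4$.

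**(c)** There is a real $\omega_n$ such that $|\Psi_{n,j}'|\asymp|\omega_n\lambda_{n-1}^j|$ on $\Omega'$ for $0\le j\le N$. We have $|\omega_n|=N^{O(1)}$, and $|\omega_n|\asymp N^3$ if $n\ge5$. For $1\le j<N$, the function $\Psi_{n,j}$ is univalent on $\Omega'$ and
$$\Psi_{n,j}(z)=\omega_n\lambda_{n-1}^j\bigl(\log(2-z)+O(\varepsilon)\bigr).\tag{4}$$

**(d)** On $\Omega$ we have $|Y_n-2|\le\varepsilon$ and $\frac1{10}\le N|Y_n'|\le10$.

*Proof.* We argue by induction. From earlier steps we use only (2), the numerical bounds in (b) and (d), and $0.9\le N|s_m|\le1.1$ for $m\ge3$. Therefore the implicit constants do not accumulate. Write $\lambda=\lambda_{n-1}$.

The function $\Pi_n$ is defined on $\Omega$ and takes values within $\varepsilon$ of $-2$. The function $A_n$ is defined on $\Omega'$, and on $D_{N/3}$ if $n\ge4$. Both have bounded distortion and derivatives of modulus $N^{O(1)}$. By (3), $\Phi_n$ has bounded distortion on $\Omega$, and $|\Phi_n'(0)|=N^{O(1)}|\lambda|^{-N}$. This gives (a).

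For $|z|<N/3$ we have $|s_nz|<1/2$. By (1),
$$\chi_n'(z)=-\frac{\Phi_n'(s_nz)}{\Phi_n'(0)}=-1+O(|z|/N).$$
Also $\chi_n(a_n)=\Psi_{n,0}(p_{n,0})=0$. This gives (b).

Put $\omega_n=-s_n^{-N}\lambda^{-N}A_n'(1)$. The derivative estimate in (c) is immediate for $j=N$. For $j<N$, (1) and (3) give
$$\Psi_{n,j}'(z)=\omega_n\lambda^j\,\frac{1+O(\varepsilon)}{z-2}.$$
This derivative lies in an open half-plane not containing $0$, and $\Omega'$ is convex, so $\Psi_{n,j}$ is univalent. For $j\ge1$, integrating from $p_{n,j}=1+O(1/N)$ gives (4). From $\chi_n'(0)=-1$ we get $|\omega_n|\asymp|s_n\Pi_n'(0)|^{-1}$, which completes (c).

Since $\lambda<0$, (4) shows that exactly one choice of $j_n$ works, and that $\omega_n\lambda^{j_n}>0$. This choice is locally constant in the parameter. On $\Omega$ we have $\operatorname{Re}\log(2-z)\ge\log1.5$. So $Y_n$ is defined there, and
$$\log Y_n=\frac{j_n}{N}\log|\lambda|+O(L/N)=\log2+O(\varepsilon/L)+O(L/N).$$
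Hence $|Y_n-2|\le\varepsilon$. Finally,
$$NY_n'(z)=\frac{2+o(1)}{(z-2)\log(2-z)}.$$
On $\Omega$ we have $1.5\le|z-2|\le4.5$ and $0.4\le|\log(2-z)|\le1.6$. This proves (d). ∎

### Choice of the parameter

Consider the map
$$\bigl(b,(a_n)_{n\ge0}\bigr)\longmapsto\Bigl(\theta,\ \bigl(Y_n(s_{n+2}\,p_{n+3,N})\bigr)_{n\ge0}\Bigr).$$
It sends the compact convex set $B\times I^{\mathbb N}$ into itself. Each of its coordinates is a continuous function of finitely many coordinates. By the Schauder–Tychonoff theorem it has a fixed point.

Fix such a parameter from now on. Then $\theta=b$, and
$$a_n=Y_n(s_{n+2}\,p_{n+3,N})\qquad(n\ge0).\tag{5}$$
Define further charts by $\phi_n(u)=\phi_{n-3}(s_nu)$ for $n\ge3$. This identity also holds for $n=2$.

**Lemma 3.** For $n\ge3$, (D1) holds for $z\in D_{N/3}$ and (D2) holds for $z\in\Omega$. Moreover,
$$u^N=\Psi_{n,j}(z)\quad\Longrightarrow\quad\phi_n(u)\to\phi_{n-1}(z)\tag{6}$$
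for $z\in\Omega'$. If $j=N$ and $n\ge4$, then (6) holds for $z\in D_{N/3}$.

*Proof.* We use induction. By (5), $A_n(p_{n,N})=\chi_{n-3}(a_{n-3})=0$. Put $z'=\Gamma_{n-1}^{N-j}(z)$. The equation $u^N=\Psi_{n,j}(z)$ then says that
$$(s_nu)^N=\chi_{n-3}\bigl(Y_{n-3}(s_{n-1}z')\bigr).$$
By (D1) and (D2) in chart $n-3$,
$$\phi_n(u)\to\phi_{n-3}\bigl(Y_{n-3}(s_{n-1}z')\bigr)\to\phi_{n-4}(s_{n-1}z')=\phi_{n-1}(z').$$
Applying (D1) in chart $n-1$ a total of $N-j$ times gives (6). Since $N$ is even, (D2) follows.

If $u^N=\chi_n(z)$, then (6) and two applications of (D2) give
$$\phi_n(u)\to\phi_{n-1}(\Pi_n(s_nz))\to\phi_{n-2}(-Y_{n-2}(s_nz))\to\phi_{n-3}(s_nz)=\phi_n(z).$$
This is (D1). ∎

For $n\equiv i \pmod 3$, (D1) gives $c_i=\phi_n(0)\to\phi_n(a_n)$. These points differ from $c_i$ and converge to it. So the orbit of $c_i$ is infinite and recurrent, and in particular it never leaves $U$. This proves the first part of Theorem D.

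## 4. The area estimate

We use a small constant $\eta$ and a large constant $M$. We choose $\eta$ first, then $M$, then $N$. Constants in $O(\cdot)$ do not depend on $\eta$ or $M$ once $N$ is large enough. Any other dependence is shown by subscripts. Put
$$\delta=\frac{\log L}{L}=o(1).$$

### 4.1. Densities and states

Fix a large integer $k$ and let $E=X\setminus U_k$. All estimates will be independent of $k$. If $z\in E$ and $z\to z'$, then $z'\in E$.

For $n\ge3$ put
$$E_n=\phi_n^{-1}(E),\qquad T_n=N\log(1/|s_n|)=NL+O(N).$$
By (D0), on the disk $|u|\le1/|s_n|$ membership in $E_n$ depends only on $w=u^N$. Let $E_n^*$ be the corresponding subset of $\{|w|\le e^{T_n}\}$.

For $t\le T_n$, let $h_n(t)$ be the proportion of the circle $|w|=e^t$ that lies in $E_n^*$. Let $H_n(t)$ be the area density of $E_n^*$ in $D_{e^t}$. Then
$$H_n(t)=\int_{-\infty}^t2e^{2(\tau-t)}h_n(\tau)\,d\tau,\qquad h_n=H_n+\tfrac12H_n'\quad\text{a.e.}\tag{7}$$
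The density of $E_n$ in $D_{e^{t/N}}$ equals $\frac2N\int_{-\infty}^te^{2(\tau-t)/N}h_n(\tau)\,d\tau$. Substituting (7) and integrating by parts gives
$$\operatorname{dens}(E_n,D_{e^{t/N}})\le\frac{H_n(t)}N+\frac2N\int_{-\infty}^te^{2(\tau-t)/N}H_n(\tau)\,d\tau.\tag{8}$$

The relation between the charts gives $H_n(t)=H_{n+3}(t+T_{n+3})$ for $t\le0$.

A *state of level $n$* is a pair $(n,t)$ with $n\ge6$ and $0<t\le T_n$. If $t\le0$, we identify $(n,t)$ with $(n+3,t+T_{n+3})$, repeatedly if necessary. Thus, for $m\ge6$, every point of $(-\infty,T_m]$ represents a state of level at least $m$. We call this half-line the *line of chart $m$*.

### 4.2. Stops along the critical orbit

For $n\ge6$, the *stops of level $n$* are the triples $(m,p,\Psi)$ in the following table. The third row lists one stop for each $j=0,\dots,N$. In every case $\Psi(p)=0$, and we put $R=|\Psi'(p)|$.

| $m$ | $p$ | $\Psi$ | order of $R$ |
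|---|---|---|---|
| $n$ | $a_n$ | $\chi_n$ | $1$ |
| $n-2$ | $-Y_{n-2}(s_na_n)$ | $\Psi_{n,0}\circ(-Y_{n-1})$ | $N^2$ |
| $n-1$ | $p_{n,j}$ | $\Psi_{n,j}$ | $N^3\lvert\lambda_{n-1}\rvert^j$ |
| $n-3$ | $a_{n-3}$ | $s_n^{-N}\chi_{n-3}$ | $e^{T_n}$ |

Write $R_{n,j}$ for the value of $R$ in the third row. Since $|A_n'|\asymp N^{-2}$, we have $R_{n,N}\asymp e^{T_n}N^{-2}$.

By Lemmas 2 and 3, each $\Psi$ has bounded distortion on $D(p,1/4)$, and on that disk
$$\Psi(z)\in E_n^*\quad\Longrightarrow\quad z\in E_m.\tag{9}$$
For the first stop, the last stop, and the stop $p_{n,N}$, both statements hold on $D(p,N/4)$. We call these three stops *wide*.

In the listed order, consecutive values of $R$ have ratio $\asymp N$, with two exceptions. The ratio is $\asymp N^2$ immediately after the first stop and immediately after $p_{n,N}$. Both of these stops are wide.

Put $t_p=N\log|p|$. We distinguish two kinds of stops.

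- The stops $p_{n,j}$ with $j\ge1$ are *central*. For them $p=1+O(1/N)$ and $p^N=\chi_{n-1}(p_{n,j-1})$, so $|t_p|\le2$.
- All other stops are *lateral*. For them $|p|\in Y_m(\Omega)$, either by definition or by (5).

For a lateral stop with $m\ge6$, (4) gives
$$t_p=\log R_{m,j_m}+O(1).\tag{10}$$

The *size* of a state $(n,t)$ at a stop of level $n$ is $\sigma=e^t/R$. It is approximately the radius of the image of the disk $|w|<e^t$ when the critical orbit reaches $p$.

**Lemma 4.** Suppose $(n,t)$ has size $\sigma$ at a stop $(m,p,\Psi)$.

**(a)** If $\sigma\le\eta$, there is $y\in[N\sigma/3,\,2N\sigma]$ such that
$$H_n(t)\le(1+O(\eta))\int_{-y}^y\kappa_y(\tau)\,h_m(t_p+\tau)\,d\tau,
\qquad \kappa_y(\tau)=\frac{2\sqrt{y^2-\tau^2}+2\pi}{\pi y^2}.\tag{11}$$
If also $y\ge1$, then $\kappa_y=O(1/y)$, $\int\kappa_y=1+4/y$, and
$$H_n(t)\le(1+O(\eta))\int_{-y}^y\kappa_y(\tau)\,H_m(t_p+\tau)\,d\tau+O(1/y)\sup_{|\tau|\le y}H_m(t_p+\tau).\tag{12}$$

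**(b)** If the stop is wide and $\eta\le\sigma\le\eta N$, then
$$H_n(t)\le C_\eta\operatorname{dens}(E_m,D_{3+2\sigma}).$$

*Proof.* (a) The function $g(\zeta)=\Psi(pe^{\zeta/N})$ has bounded distortion on $D_{N/10}$, with $g(0)=0$ and $|g'(0)|=R|p|/N$. By (1), $g'=g'(0)(1+O(\eta))$ on $D_{2\eta N}$.

Take $y=(1+C\eta)N\sigma/|p|$, with $C$ a sufficiently large absolute constant. Then $g(D_y)\supset D_{e^t}$. By (9) and change of variables, $H_n(t)$ is at most $1+O(\eta)$ times the density in $D_y$ of
$$\{\zeta:pe^{\zeta/N}\in E_m\}.$$
On the vertical line $\operatorname{Re}\zeta=\tau$, this set has period $2\pi$ and occupies the proportion $h_m(t_p+\tau)$. It therefore meets a segment of length $l$ in measure at most $(l+2\pi)h_m(t_p+\tau)$. This gives (11).

By (7), for $v>0$,
$$\int_{-v}^v h_m(t_p+\tau)\,d\tau\le\int_{-v}^vH_m(t_p+\tau)\,d\tau+\tfrac12H_m(t_p+v).$$
The kernel $\kappa_y$ is a superposition of indicator functions of intervals $[-v,v]$, with total weight $\kappa_y(0)$. This gives (12).

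(b) By (1), $\Psi'=\Psi'(p)(1+O(\eta))$ on $D(p,2\sigma)$. The image of this disk therefore contains $D_{e^t}$. Now apply (9), using $D(p,2\sigma)\subset D_{3+2\sigma}$ and $(3+2\sigma)/\sigma\le 2+3/\eta$. ∎

### 4.3. Counting states

Let $c>0$ be a small absolute constant. Call a state

- *good* if $\sigma\in[L^2/N,\eta]$ at some central stop;
- *large* if $\sigma\in[L^2/N,\eta]$ at some stop, or $\sigma\in[\eta,\eta N]$ at some wide stop;
- *medium* if $\sigma\in[M/N,L^2/N]$ at some stop;
- *small* if $\sigma\in[c\eta/N,M/N]$ at some stop.

These classes may overlap. Every good state is large.

**Lemma 5.**

**(a)** Every state is large, medium or small.

**(b)** In any interval of length at least $L^2/3$ in the line of a chart $m\ge6$, the proportion of states that are not good is $O(\delta)$.

**(c)** Let $(m,p,\Psi)$ be a stop with $m\ge6$, and let $y>0$. In the interval $[t_p-y,t_p]$ of the line of chart $m$, the states that are not large have measure at most $C_\eta+O(\delta y)$.

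*Proof.* (a) The size at the first stop is at least $1/2$. Consider the last stop at which $\sigma\ge c\eta/N$. If it is the final stop of the list, then it is wide and $\sigma\le2$. Otherwise, the bounds on consecutive ratios of $R$ give $\sigma\le\eta$, or $\sigma\le\eta N$ if the stop is wide.

(b) At level $n$, the good states form the intervals
$$\bigl[\log R_{n,j}-L+2\log L,\ \log R_{n,j}+\log\eta\bigr],\qquad1\le j\le N.$$
Their left endpoints are spaced $L+O(1)$ apart. The gaps between them have length $O(\log L)$. They also leave uncovered an interval of length $O(L)$ at each end of $(0,T_n]$.

Since $T_n\asymp NL$, the states that are not good have measure $O(\delta l+L)$ in any interval of length $l$. This gives (b).

(c) By (a), a state that is not large has size in $[c\eta/N,L^2/N]$ at some stop. Each stop accounts for an interval of such states of length $O(\log L)$. Within a level, these intervals have left endpoints spaced at least $L-O(1)$ apart. So states that are not large have measure $O(\log L)$ in any interval of length $L$. This proves (c) when $y\ge L/2$.

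For $y<L/2$, it suffices to show that all $t\in[t_p-L/2,\ t_p-C_\eta]$ represent large states, for a suitable $C_\eta$.

If $p$ is lateral, then by (10) the state $(m,t)$ has size $\asymp e^{t-t_p}$ at the stop $p_{m,j_m}$. If $p$ is central, then $t<0$, and the state has size $\asymp e^{t-t_p}$ at the last stop of level $m+3$. In both cases this size lies in $[L^2/N,\eta]$. ∎

### 4.4. The drift inequality

Put $x=0.9$. The two numerical facts we need are
$$\tfrac12(x^{-1}+x^2)<0.97,\qquad \tfrac12x^{-3}<0.7.\tag{13}$$

Let $\mathcal G$, $\mathcal L$ and $\mathcal A$ be the suprema of $x^{-n}H_n(t)$ over good states, large states and all states, respectively. These numbers are finite. Indeed, $U_k$ is a neighborhood of each $c_i$, so $H_n$ vanishes for large $n$.

States of level $6\le n\le9$ satisfy $x^{-n}H_n(t)\le3$. In the four cases below we assume $n\ge10$, so every stop has $m\ge n-3\ge7$.

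**Good states.** Apply (12) at a central stop. Here $m=n-1$, $|t_p|\le2$ and $L^2/3\le y\le2\eta N$.

In $[t_p-y,t_p+y]$, the positive points represent states of level $n-1$. The other points represent states of level $n+2$. Since $\kappa_y$ is even, each of these two parts has weight $\frac12+O(1/y)$. By Lemma 5(b), the states that are not good have total weight $O(\delta)$. Hence
$$x^{-n}H_n(t)\le\bigl(1+O(\eta)+o(1)\bigr)\frac{x^{-1}+x^2}{2}\,\mathcal G+O(\delta)\mathcal A.$$
For small $\eta$ and large $N$, (13) gives
$$\mathcal G\le\max\{3,\ 0.98\,\mathcal G+O(\delta)\mathcal A\}.\tag{14}$$

**Large states.** If $\sigma\in[L^2/N,\eta]$ at some stop, then (12) and Lemma 5(b) give
$$H_n(t)=O\bigl(x^m(\mathcal G+\delta\mathcal A)\bigr).$$
If $\sigma\in[\eta,\eta N]$ at a wide stop, use Lemma 4(b) and then (8). Split the integral in (8) into intervals of length $N$, and apply Lemma 5(b) to each. This gives the same bound, with a constant depending on $\eta$. Thus
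$$\mathcal L\le\max\{3,\ C_\eta(\mathcal G+\delta\mathcal A)\}.\tag{15}$$

**Medium states.** Apply (12), now with $y\ge M/3$. The half $\tau>0$ has weight $\frac12+O(1/M)$, and on it we use the bound $x^m\mathcal A$. On the half $\tau<0$, Lemma 5(c) shows that the states that are not large have weight $O(C_\eta/M+\delta)$. Therefore
$$x^{-n}H_n(t)\le O(\mathcal L)+(1+O(\eta))\,x^{-3}\Bigl(\tfrac12+O(C_\eta/M+\delta)\Bigr)\mathcal A.$$
By (13), for small $\eta$, then large $M$, then large $N$,
$$x^{-n}H_n(t)\le O(\mathcal L)+0.8\,\mathcal A.\tag{16}$$
The constants $\eta$ and $M$ are now fixed.

**Small states.** We first prove a claim. Fix any constant $M'$. If a state of level $n'\ge7$ has size in $[c\eta/N,M'/N]$ at a central stop, then, for large $N$,
$$H_{n'}(t)\le C_{\eta,M'}\,x^{n'}\mathcal L.\tag{17}$$
Indeed, in (11) we have $c\eta/3\le y\le2M'$ and $|t_p|\le2$. By (7),
$$H_{n'}(t)\le C_\eta\int_{-2M'-2}^{2M'+2}h_{n'-1}(\tau)\,d\tau\le C_{\eta,M'}\,H_{n'-1}(2M'+2).$$
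The state $(n'-1,2M'+2)$ has size $\asymp e^{2M'+2}$ at its first stop, which is wide. So this state is large when $N$ is large, and (17) follows.

Now consider a small state of level $n\ge10$. If the relevant stop is central, apply (17) with $M'=M$. If it is lateral, (11) and (7) give in the same way
$$H_n(t)\le C_{\eta,M}\,H_m(t_p+2M).$$
By (10), the state $(m,t_p+2M)$ has size $\asymp e^{2M}/N$ at the central stop $p_{m,j_m+1}$. So (17) applies to it, with $M'$ an absolute multiple of $e^{2M}$. In both cases $x^{-n}H_n(t)\le C_{\eta,M}\mathcal L$.

**Conclusion.** By Lemma 5(a), (16) and the estimate for small states,
$$\mathcal A\le\max\{3,\ C_{\eta,M}\mathcal L+0.8\,\mathcal A\}.\tag{18}$$
Since the suprema are finite, (14), (15) and (18) imply
$$\mathcal A\le C_*(1+\delta\mathcal A),$$
where $C_*$ is independent of $N$ and $k$. Take $N$ so large that $C_*\delta\le1/2$. Then $\mathcal A\le2C_*$.

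By (8), for $n\ge6$ the density of $E_n$ in $D_\varrho$ is at most $4C_*x^n$ whenever $\varrho\le1/|s_n|$. As $k\to\infty$, the set $E$ increases to $X\setminus K$. So the same bound holds for $\phi_n^{-1}(X\setminus K)$.

Every small disk $D(c_i,r)$ equals $\phi_n(D_\varrho)$ for some $n$ and some $1\le\varrho\le1/|s_n|$. By Lemma 2(a), $r\ge\mathrm{const}\cdot(2N)^{-n}$. Hence $x^n\le\mathrm{const}\cdot r^\alpha$, with $\alpha=\log(1/x)/\log(2N)$. This proves Theorem D. ∎

## 5. Proof of Theorems A and C

### 5.1. The seed

Take $3\nu$ equally spaced points $e_{i,l}$ spanning $[\frac14,\frac12]$, where $i\in\mathbb Z/3$ and $0\le l<\nu$. Put
$$c_i=e_{i,0},\qquad \phi_i(u)=c_i-u/N^2,\qquad e_{i,\nu}=N^{1-N}\phi_i(a_i).$$
Define $f$ by the branches
$$z\mapsto Nz\qquad\text{and}\qquad z\mapsto e_{i,l+1}+N(z-e_{i,l})^2\quad(0\le l<\nu),$$
each restricted to its preimage of $D_1$. These domains are analytic Jordan domains with disjoint closures in $D_{3/4}$. The total degree is $6\nu+1$.

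To reach a given larger degree $d$, add real affine branches mapping small disks centered in $(-\frac12,-\frac14)$, with disjoint closures, onto $D_1$. Let their slopes alternate in sign from right to left, starting with a negative slope.

Let $U$ be the union of all the domains. The two endpoints of each real gap between consecutive domains have the same image, either $1$ or $-1$. The rightmost endpoint of $U\cap\mathbb R$ maps to $1$.

For $|u|<N$ and $1\le l\le\nu$, induction gives $f^l(\phi_i(u))=e_{i,l}+N^{-1}(u/N)^{2^l}$. Hence
$$f^\nu(\phi_i(u))=N^{1-N}\phi_i(a_i-u^N).\tag{19}$$
Let $B$ be a point, and put
$$\chi_i(z)=a_i-z,\qquad Y_i(z)=\bigl(N^{j_*+2}c_{i-1}-N^{j_*}z-N^2c_i+a_i\bigr)^{1/N}.$$
On $D_4$ we have $Y_i=2+O(L/N)$ and $|Y_i'|\asymp N^{-3}$. So (2) holds.

Formula (19) gives (D0). Following it by $N-1$ iterates of $z\mapsto Nz$ gives (D1). Finally,
$$\phi_i\bigl(a_i-Y_i(z)^N\bigr)=N^{j_*}\phi_{i-1}(z),$$
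so (19) followed by $N-1-j_*$ such iterates gives (D2).

This is therefore a seed. Choose the parameter as in Theorem D. Then $K$ has positive area.

### 5.2. The critical components are points

We claim that for each $n\ge2$ there is a Jordan curve $\gamma_n\subset\{1.4<|u|<1.6\}$ surrounding $0$, with $\phi_n(\gamma_n)\cap K=\emptyset$.

Let $j=\lfloor N\log1.5/L\rfloor$. For $n=2$, take
$$\gamma_2=\{u:|\phi_2(a_2-u^N)|=0.9\,N^j\}.$$
This is the preimage under $u^N$ of a circle of radius $0.9N^{j+2}$ with center $O(N^2)$. So it is a Jordan curve around $0$ on which $|u|=1.5+o(1)$. By (19), an iterate sends $\phi_2(\gamma_2)$ into the circle $|z|=0.9$, which is outside $U$.

Suppose $\gamma_{n-1}$ is given. Its interior lies in $\Omega'$ and contains $p_{n,j}$. By Lemma 2(c), $\Psi_{n,j}(\gamma_{n-1})$ is a Jordan curve around $0$. On it $|w|\asymp|\omega_n\lambda_{n-1}^j|$, because $|\log(2-z)|\asymp1$ for $1.4\le|z|\le1.6$.

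Let $\gamma_n$ be the preimage of this curve under $u^N$. It is a Jordan curve around $0$ on which $|u|=1.5+o(1)$. By (6), $\phi_n(\gamma_n)$ misses $K$. This proves the claim.

The curves $\phi_n(\gamma_n)$ shrink to the points $c_i$. Hence each $\{c_i\}$ is a component of $K$.

### 5.3. Straightening

We use the standard straightening surgery [DH], keeping track of the real structure.

Let $W$ be the upper half of $D_{3/4}\setminus\overline U$. Let $S$ be the rectangle $(0,\log2)\times(0,d\pi)$, with short horizontal slits starting from its left side. The heights of the slits are $\pi$ times the proper partial sums of the degrees of the branches, counted from right to left.

Prescribe a boundary correspondence from $W$ to $S$ as follows:

- On the upper boundary arcs of $U$, use branches of $\log f$, mapping onto the successive segments of the left side.
- On the outer semicircle, use $\log(2(4z/3)^d)$, mapping onto the right side.
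- Map the two outer real segments to the bottom and top sides.
- Map each real gap to the two sides of the corresponding slit, with a quadratic fold at the tip.

The arcs are analytic and the corners are right angles, so this extends to a quasiconformal homeomorphism $Z:W\to S$.

Define $\tilde f=f$ on $U$, $\tilde f=e^Z$ on $W$, and $\tilde f(z)=2(4z/3)^d$ for $|z|\ge3/4$. Extend it by continuity and reflection in $\mathbb R$. The result is a real-symmetric quasiregular map of degree $d$, whose set of bounded orbits is $K$.

Each orbit meets the region where $\tilde f$ is not holomorphic at most once. By the measurable Riemann mapping theorem, there is a real-symmetric quasiconformal map $\psi$ such that $Q=\psi\circ\tilde f\circ\psi^{-1}$ is a real polynomial of degree $d$. Its filled Julia set $\psi(K)$ has positive area, since $\psi^{-1}$ preserves null sets.

There is one real critical point for each of the $3\nu$ quadratic branches, and one for each of the $d-3\nu-1$ gaps. These are $d-1$ distinct points. So all critical points of $Q$ are real and simple.

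The critical points in the gaps escape. The others are forward images of the points $\psi(c_i)$. Polynomials map components of the filled Julia set onto components, so these critical points are point components. They have infinite orbits, so none of these components is periodic.

By (T1), $K(Q)$ is totally disconnected. Thus $J(Q)=K(Q)$ is a Cantor set of positive area. This proves Theorem A. ∎

### 5.4. Bubbles

Before straightening, add the branch $z\mapsto\frac58+N(z-\frac58)^2$, restricted to its preimage of $D_1$.

All points of a component of the non-escaping set follow the same sequence of branches. So the points of the old set $K$ remain point components. The closed disk $\overline D(\frac58,\frac1N)$ is now an invariant component. It is the only periodic component containing a critical point, and no other critical orbit meets it.

After straightening, this component and its iterated preimages are countably many disjoint closed Jordan disks. By (T1), every other component is a point. The Julia set is therefore a Cantor set with bubbles. It contains a quasiconformal image of the old $K$, so it has positive area.

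This proves Theorem C for every $d\ge6\nu+3$. ∎

## 6. Proof of Theorem B

### 6.1. The seed

Let $X=\mathbb C\times\mathbb Z/3$ and $B=[1-\frac1N,1+\frac1N]^3$. For $b\in B$ define
$$F(z,i)=(b_i-2z^N,\ i-1).$$
Let $f$ be the restriction of $F$ to $D_2\times\mathbb Z/3$. Then $K$ is the set of points with bounded $F$-orbit. Let $c_i=(0,i)$. The restriction of $F^3$ to plane $0$ is a real polynomial $P$ of degree $N^3$ with real critical values.

The function $\Lambda_i(z)=-((b_i-z)/2)^{1/N}$ is an inverse branch of $F$, from plane $i-1$ to plane $i$. On $D(-\frac12,1)$ it satisfies
$$\Lambda_i=-1+O(1/N),\qquad \Lambda_i'(z)=-\frac{\Lambda_i(z)}{N(b_i-z)}.$$
It is increasing on the real axis. If $z=-1+O(1/N)$, then
$$\Lambda_i(z)=-1+O(N^{-2}),\qquad \Lambda_i'(z)=\frac{1+O(1/N)}{2N}.$$
Hence $\Lambda_{i,l}:=\Lambda_{i-1}\circ\dots\circ\Lambda_{i-l}$ satisfies
$$|\Lambda_{i,l}'|\asymp(2N)^{-l}\quad\text{on }D(-\tfrac12,1),\qquad 1\le l\le N+2.$$

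Choose $l\in\{N,N+1,N+2\}$ with $l\equiv2\pmod3$. Choose $j\equiv0\pmod3$ with
$$l-j=\frac{N\log2}{\log(2N)}+O(1).$$
Define real numbers $\rho_i$ by $2\rho_i^{N-1}=-\Lambda_{i,l}'(0)$. Then $|\rho_i|\asymp1/N$. Put
$$\phi_i(u)=(\rho_iu,\,i),\qquad \theta_i=-\Lambda_{i,l}(\rho_ia_i),$$
$$\chi_i(z)=\frac{\Lambda_{i,l}(\rho_iz)+\theta_i}{2\rho_i^N},\qquad
Y_i(z)=\left(\frac{\Lambda_{i,j}(\rho_{i-1}z)+\theta_i}{2\rho_i^N}\right)^{1/N}.$$
We have $\theta_i=1+O(N^{-2})$, so $\theta\in B$. Also $\chi_i(a_i)=0$, and $\chi_i'=-1+O(1/N)$ on $D_4$ by (1).

Write $\theta_i=-\Lambda_{i,j}(v_i)$, where $v_i=\Lambda_{i,l-j}(\rho_ia_i)=-1+o(1)$. The numerator in the formula for $Y_i$ is then positive and $\asymp(2N)^{-j}$ at $z=0$. Its derivative on $D_4$ has modulus $\asymp(2N)^{-j}/N$. The denominator is positive and $\asymp(2N)^{-l}/N$. Thus
$$Y_i=2+O(L/N),\qquad |Y_i'|\asymp N^{-2},$$
and (2) holds.

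Condition (D0) is clear. Suppose $b=\theta$. If $u^N=\chi_i(z)$, then $F$ sends $\phi_i(u)$ to $-\Lambda_{i,l}(\rho_iz)$. It sends $\phi_i(\pm Y_i(z))$ to $-\Lambda_{i,j}(\rho_{i-1}z)$. Since $F$ is even, a further $l$ or $j$ iterates give (D1) or (D2), respectively.

This is therefore a seed. Choose the parameter as in Theorem D. All critical orbits are bounded, so $K(P)$ is connected. It has positive area.

### 6.2. All cycles are repelling

The points $c_i$ are recurrent and have infinite orbits, so none of them converges to a cycle. Hence $P$ has no attracting or parabolic cycle in $\mathbb C$.

The closure of the postcritical set is contained in $\mathbb R$. It cannot contain the boundary of a bounded domain, so there is no Siegel disk. A Cremer point would lie in this closure and so have a real multiplier, which is impossible.

Thus all cycles in $\mathbb C$ are repelling. By the classification of Fatou components, $J(P)=K(P)$.

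### 6.3. The polynomial is non-renormalizable

Let $P^r:U'\to V'$ be a polynomial-like restriction of degree at least two, with connected filled Julia set $K'$. The continua $K'_t=F^t(K')$ satisfy $K'_{t+3r}=K'_t$. One of them contains some $c_i$, and therefore also the different real point $F^{3r}(c_i)$.

In each plane, $K$ is full and has empty interior, so no compact subset of $K$ separates the plane. A non-separating continuum that is symmetric about $\mathbb R$ meets $\mathbb R$ in an interval. Apply this to the union of $K'_t$ and its mirror image. It follows that $K'_t$ contains a non-degenerate real interval with endpoint $c_i$.

For some large $n$, this interval contains $\phi_n([0,2+\varepsilon])$ or $\phi_n([-2-\varepsilon,0])$. By (D2), an iterate of it contains
$$\phi_{n-1}(\Omega\cap\mathbb R)\supset\phi_{n-1}([-2-\varepsilon,0]).$$
Repeating this step, we find an iterate containing $\phi_0([-2-\varepsilon,0])$.

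The image of this last interval under $F^{j+1}$ contains $v_0$, which is the image of $c_0$. It also contains $0$, which is the image of $\phi_0(-Y_0(0))$. Since $F(v_0)=-1+o(1)<0<F(0)$, we have obtained a real interval containing both the critical point of its plane and a zero of $F$.

This property persists under $F$. Indeed, the image of such an interval contains some $[0,b_i]$, and $F(b_i)=-1+o(1)$ because $b_i=1+O(N^{-2})$. By periodicity, every $K'_t$ contains the critical point of its plane.

Each of the $3r$ maps $F:F^t(U')\to F^{t+1}(U')$ therefore has degree $N$. So $P^r:U'\to V'$ has the full degree $N^{3r}$. Then $K'$ is completely invariant under $P^r$, and $K'=K(P)$.

Thus $P$ is non-renormalizable. By (T2), $J(P)$ is locally connected. This proves Theorem B. ∎
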